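# Non-Type I $C^*$-Algebras without Type II Representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glimm proved that a separable $C^*$-algebra which is not of type I has factor representations of types II and III. Sakai removed the separability hypothesis for type III, and the question for type II was left open. We answer it in the negative, using no axioms beyond ZFC. There is a simple, unital, exact $C^*$-algebra whose enveloping von Neumann algebra is the direct sum of an atomic algebra and a single factor, and this factor is non-injective and of type $\mathrm{III}_1$. The example has density character $2^{\aleph_0}$, which is the least possible for a bidual of this form. The proof uses the fact that states supported by a finite rank projection cannot lose all their mass.

**Mathematics Subject Classification.** Primary 46L05; Secondary 46L30, 46L36, 46L54.

## §1. Introduction

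A von Neumann algebra is *atomic* if it is a direct sum of type I factors, and *diffuse* if it has no minimal projections. For any $C^*$-algebra $A$, the enveloping von Neumann algebra $A^{**}$ is the direct sum of an atomic part and a diffuse part. The atomic part accounts for the direct sums of irreducible representations, and the diffuse part for the representations with no irreducible subrepresentation.

Suppose $A$ is not of type I, and consider the following statements about its non-zero representations.

1. $A$ has a factor representation of type III.
2. $A$ has a representation of type II.
3. $A$ has a representation which generates a diffuse injective von Neumann algebra.
4. $A$ has two disjoint representations, neither of which has an irreducible subrepresentation.

For separable $A$ all four are true, by the work of Glimm [8] and its refinement by Maréchal [13]. Sakai [16], [17] proved (1) for arbitrary $A$. His method does not give (2), and the problem whether (2) always holds, usually stated for factor representations, goes back to that time; see [18, §4.6] and [3, IV.1.5]. Anderson and Bunce [2] obtained a type $\mathrm{II}_\infty$ factor representation of the Calkin algebra from the continuum hypothesis. As far as we know, the general problem has remained open.

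A related question is Naimark's problem, which concerns the atomic part. Akemann and Weaver [1] used Jensen's diamond principle to construct a non-elementary $C^*$-algebra with only one irreducible representation, and Tanaka [20] recently constructed one in ZFC. Tanaka's algebra has a faithful tracial representation, so it satisfies (2).

We will show that (2), (3) and (4) can all fail together. *There is a simple, unital, exact $C^*$-algebra of cardinality $\mathfrak c=2^{\aleph_0}$ such that the diffuse part of its bidual is a single non-injective factor of type $\mathrm{III}_1$.* Thus, apart from direct sums of irreducible representations, this algebra has just one representation up to quasi-equivalence.

One step of the proof has a parallel in Brown's theory of nearly relatively compact projections [5]. Brown measures the non-compactness of a projection by the mass which its states can lose in a weak\* limit. In his examples the loss occurs when vectors move weakly to $0$ against a copy of the compact operators. We use a similar loss to determine states.

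At each stage of a transfinite construction we adjoin isometries $\ell$ such that the operators $b\ell\ell^*b'$ span a copy of the compact operators. Any mass which a state leaves on this copy is carried by nearly relatively compact projections, and so it cannot escape. But a state with diffuse centralizer is invariant under an operator whose powers move every vector weakly to $0$. Such a state therefore leaves no mass there, and this determines it from its restriction to a separable subalgebra. There are then only $\mathfrak c$ states to deal with, and for each we provide an element which prevents it from being tracial on its support.

Several ingredients are borrowed. The isometries are Pimsner's creation operators [15]. The elements just mentioned are Shlyakhtenko's generalized circular elements [19]. The idea that invariance under a diffuse subalgebra forces a state to vanish on the other letters of a free product appears, for a different purpose, in Boutonnet and Carderi [4] and Ozawa [14]. The plan of treating states one at a time in a transfinite construction follows [1].

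Section 2 contains the results on escape of mass, and Section 3 the calculations with creation operators. The algebra is constructed in Section 4, and its bidual is determined in Section 5. Section 6 contains some remarks and questions.

## §2. Invariant States and Escape of Mass

Except for the algebras $\mathcal K(H)$ of compact operators and the algebra $K$ below, $C^*$-algebras are unital and subalgebras have the same unit. If $B\subset C$, we regard $B^{**}$ as a subalgebra of $C^{**}$. States and representations are extended normally to the bidual without change of notation. We write $|x|^2$ for $x^*x$, and $\eta\times\eta'$ for the rank one operator $\zeta\mapsto(\zeta,\eta')\eta$.

We recall a result of Brown. For a $C^*$-algebra $K$ and a non-zero projection $p$ in $K^{**}$, let
$$\alpha(p)=\inf\{\|a\|: a=a^*\in K,\ p\le pap\}.$$
Then $p$ is *nearly relatively compact* if $\alpha(p)<\infty$. By [5, Theorem 2.9], $\alpha(p)^{-1}$ is the least norm of a functional in the weak\* closure of the set of states supported by $p$. In particular, if $p$ is nearly relatively compact, then no sequence of such states tends to $0$.

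An element $u$ of a von Neumann algebra will be called *diffuse* if $u^*u=uu^*$ is a projection and $u^n\to0$ $\sigma$-weakly. A Haar unitary in a direct summand is an example. If $u\in C^{**}$, a state $\omega$ of $C$ is *$u$-invariant* if $\omega(u^*xu)=\omega(x)$ for all $x$ in $C$, and hence for all $x$ in $C^{**}$.

**Lemma 2.1.** *Let $U$ be a diffuse element of $B(H)$, and let $f$ be a positive functional on $\mathcal K(H)$ such that $f(U^*kU)=f(k)$ for all $k$. Then $f=0$.*

*Proof.* Write $f=\operatorname{Tr}(h\,\cdot)$, so that $UhU^*=h$. If $e=U^*U=UU^*$, then $h=ehe$ and $Uh=UhU^*U=hU$.

Suppose $h\ne0$, and choose $\varepsilon>0$ so that the spectral projection $p=E_{[\varepsilon,\infty)}(h)$ is non-zero. Since $p\le p(\varepsilon^{-1}h)p$ and $h$ is compact, $p$ is nearly relatively compact in $\mathcal K(H)^{**}$. Also $p\le e$ and $p$ commutes with $U$. Thus for a unit vector $\eta$ in $pH$, the vectors $U^n\eta$ are unit vectors in $pH$ which tend weakly to $0$. The corresponding states of $\mathcal K(H)$ are supported by $p$ and tend to $0$, a contradiction. ∎

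*Remark.* This is the simplest case of Brown's criterion, since $p$ has finite rank. Its use is that it applies to every copy of the compact operators which arises as in the next theorem.

**Theorem 2.2.** *Let $B\subset C$, let $\chi$ be a state of $B$, and let $\ell$ be an element of $C$ such that $\ell^*b\ell=\chi(b)1$ for all $b$ in $B$. If $u$ is a diffuse element of $B^{**}$ and $\omega$ is a $u$-invariant state of $C$, then*
$$\omega(b\ell\ell^*b^*)=0\qquad\text{for all } b\in B.$$

*Proof.* Let $(\pi,H,\xi)$ be the GNS representation of $\chi$. The formula $L(\pi(b)\xi)=b\ell$ defines a linear isometry $L:H\to C$, and
$$L(\eta')^*\,b\,L(\eta)=(\pi(b)\eta,\eta')1\qquad(\eta,\eta'\in H,\ b\in B).$$
By normality this also holds for $b$ in $B^{**}$. Expanding $|bL(\eta)-L(\pi(b)\eta)|^2$, we find that $bL(\eta)=L(\pi(b)\eta)$ for $b$ in $B^{**}$.

It follows that $\theta(\eta\times\eta')=L(\eta)L(\eta')^*$ defines a $*$-homomorphism $\theta:\mathcal K(H)\to C$, and that $u^*\theta(k)u=\theta(\pi(u)^*k\pi(u))$. Lemma 2.1, with $U=\pi(u)$, gives $\omega\circ\theta=0$. Finally, $b\ell\ell^*b^*=\theta(\pi(b)\xi\times\pi(b)\xi)$. ∎

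**Lemma 2.3.** *Let $B\subset C$, and let $u$ be a diffuse element of $B^{**}$. Every $u$-invariant state $\psi$ of $B$ extends to a $u$-invariant state of $C$.*

*Proof.* Let $\omega_0$ be any state of $C$ which extends $\psi$, and put
$$\omega_n(x)=\frac1n\sum_{m=1}^n\omega_0(u^{*m}xu^m).$$
Each $\omega_n$ extends $\psi$, and $|\omega_n(u^*xu)-\omega_n(x)|\le 2\|x\|/n$. Let $\omega$ be a weak\* cluster point of $(\omega_n)$.

Given $\varepsilon>0$, Kaplansky's density theorem provides a contraction $b$ in $B$ with $\psi(|u-b|^2)<\varepsilon^2$. For every state $\omega'$ which extends $\psi$, the Schwarz inequality gives
$$|\omega'(u^*xu)-\omega'(b^*xb)|\le2\varepsilon\|x\|.$$
Apply this to $\omega_n$ and to $\omega$. Since $b^*xb\in C$ for $x$ in $C$, we obtain $|\omega(u^*xu)-\omega(x)|\le4\varepsilon\|x\|$, and $\varepsilon$ is arbitrary. ∎

## §3. Creation Operators

Let $B\subset C$, and let $\chi$ be a state of $B$. We call elements $\ell_1,\dots,\ell_6$ of $C$ a *$\chi$-system over $B$* if
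$$\ell_k^*b\ell_m=\delta_{km}\chi(b)1\qquad(b\in B).$$
We speak of a *system over $B$* if this holds for some $\chi$. Equivalently, the $\ell_k$ are isometries and each matrix $[\ell_k^*b\ell_m]$ is a scalar multiple of the identity matrix.

For any $B$ and $\chi$ there is a $C^*$-algebra $\mathcal T(B,\chi)$ which contains $B$ and is generated by $B$ and a $\chi$-system. Namely, let $H_\chi$ be the GNS space of $\chi$, with cyclic vector $\xi_\chi$, and take the Toeplitz algebra [15] of the $B$-correspondence $(H_\chi\otimes\mathbb C^6)\otimes B$. Then $\ell_k$ is the creation operator of $\xi_\chi\otimes e_k\otimes1$. If $B$ is nuclear, so is $\mathcal T(B,\chi)$ ([12, Theorem 7.2]).

A state $\omega$ of $C$ is a *vacuum* for a system over $B$ if $\omega(b\ell_k\ell_k^*b^*)=0$ for all $b$ in $B$ and all $k$. By the Schwarz inequality this implies
$$\omega(b\ell_ky)=\omega(y\ell_k^*b)=0\qquad(b\in B,\ y\in C).\tag{3.1}$$

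**Lemma 3.1.** *Let $(\ell_k)$ be a system over $B$, and let $B_0$ be a $C^*$-subalgebra of $B$. Every $x$ in the $*$-algebra generated by $B_0$ and the $\ell_k$ can be written $x=x_0+x'$, where $x_0\in B_0$ and $x'$ is a finite sum of terms $b\ell_ky$ and $y\ell_k^*b$ with $b\in B_0$, $y\in C$. For any such expression and any vacuum $\omega$,*
$$\omega(dxd')=\omega(dx_0d')\qquad(d,d'\in B).$$

*Proof.* We may assume that $x$ is a word $b_0t_1b_1\cdots t_nb_n$, where $b_j\in B_0$ and each letter $t_j$ is some $\ell_m$ or $\ell_m^*$. Replace factors $\ell_k^*b\ell_m$ by scalars for as long as possible. In the remaining word, all the unstarred letters precede all the starred ones. Thus either there are no letters, or the first is unstarred, or the last is starred. The final assertion follows from (3.1). ∎

Given a system, we put
$$c_k=\ell_{2k-1}+k^{-1/2}\ell_{2k}^*\qquad(k=1,2,3).$$
Part (a) below is an operator-valued form of a calculation in [19]. We give a direct proof, since $\chi$ need not be faithful.

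**Proposition 3.2.** *Let $\omega$ be a vacuum for a $\chi$-system over $B$, and assume $\omega|_B=\chi$.*

(a) $\omega(c_kx)=k^{-1}\omega(xc_k)$ *for all $x$ in $C^*(B,c_1,c_2,c_3)$.*

(b) $\omega(c_k^*bc_kb')=\omega(b)\omega(b')$ *for all $b,b'$ in $B^{**}$.*

(c) *$c_1$ is a circular element with respect to $\omega$.*

*Proof.* (a) Consider a word $w=b_0t_1b_1\cdots t_nb_n$ as in the last proof, with $b_j\in B$. Let $w_{<j}$ and $w_{>j}$ be the parts of $w$ to the left and right of $t_j$. Call $w$ *balanced* if its letters form a correct sequence of parentheses when starred letters are read as opening and unstarred letters as closing.

Deleting an adjacent pair consisting of a starred letter followed by an unstarred one does not affect whether a word is balanced. Hence a balanced word belongs to $B$. An unbalanced word reduces to a multiple of a word to which (3.1) applies, so $\omega$ vanishes on it.

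The word $\ell_m^*w$ is balanced if and only if there is a $j$ such that $t_j$ is unstarred and both $w_{<j}$ and $w_{>j}$ are balanced. This $j$ is unique. In that case $\ell_m^*w=\chi(w_{<j})w_{>j}$ if $t_j=\ell_m$, and $\ell_m^*w=0$ otherwise. This proves the first of the following formulas, and the second is proved in the same way:
$$\omega(\ell_m^*w)=\sum_{j:\ t_j=\ell_m}\omega(w_{<j})\omega(w_{>j}),\qquad
\omega(w\ell_m)=\sum_{j:\ t_j=\ell_m^*}\omega(w_{<j})\omega(w_{>j}).$$

Now let $x=b_0y_1b_1\cdots y_nb_n$, where each $y_j$ is some $c_m$ or $c_m^*$, and put
$$\Sigma=\sum_{j:\ y_j=c_k^*}\omega(x_{<j})\omega(x_{>j}).$$
Expand each $y_j$ in terms of the $\ell_m$. The letters $\ell_{2k}$ and $\ell_{2k-1}^*$ occur only in $c_k^*$, with coefficients $k^{-1/2}$ and $1$ respectively. By (3.1) and the two formulas,
$$\omega(c_kx)=k^{-1/2}\omega(\ell_{2k}^*x)=k^{-1}\Sigma,\qquad \omega(xc_k)=\omega(x\ell_{2k-1})=\Sigma .$$
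Such elements $x$ span a dense subspace of $C^*(B,c_1,c_2,c_3)$.

(b) For $b,b'$ in $B$, (3.1) gives $\omega(c_k^*bc_kb')=\omega(\ell_{2k-1}^*b\ell_{2k-1}b')=\omega(b)\omega(b')$. Both sides are separately $\sigma$-weakly continuous in $b$ and $b'$.

(c) The isometries $\ell_1,\ell_2$ have orthogonal ranges, and $\omega(\ell_1\ell_1^*)=\omega(\ell_2\ell_2^*)=0$. Thus they have the same joint $*$-distribution as two creation operators on the full Fock space in the vacuum state. There $\ell_1+\ell_2^*$ is the standard circular element [21]. ∎

## §4. The Construction

We identify $\mathfrak c$ with its initial ordinal, and each ordinal with the set of smaller ordinals. Recall that $\mathfrak c$ has uncountable cofinality. Let $T_0$ be the CAR algebra, and fix a countable dense subset of $T_0$.

We will construct a $C^*$-algebra $T$ generated by $T_0$ and isometries $\ell_{i,k}$, where $i<\mathfrak c$ and $1\le k\le6$. For $J\subset\mathfrak c$, write
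$$T(J)=C^*(T_0,\ \ell_{j,k}: j\in J,\ 1\le k\le 6).$$
A state of an algebra containing $T(J)$ is *$J$-diffuse* if it is $u$-invariant for some diffuse $u$ in $T(J)^{**}$. The trace of $T_0$ is invariant under a Haar unitary in the corresponding $\mathrm{II}_1$ summand of $T_0^{**}$. So by Lemma 2.3, every $C^*$-algebra containing $T_0$ has an $\emptyset$-diffuse state.

A *code* is a pair $(J,f)$ as follows. The set $J$ is a countable subset of $\mathfrak c$. The function $f$ is complex valued, and is defined on the countable set of formal words in the symbols $\ell_{j,k},\ell_{j,k}^*$ ($j\in J$) and the chosen elements of $T_0$. There are $\mathfrak c$ codes. List them as $(I_i,f_i)$, $i<\mathfrak c$, so that each occurs for an unbounded set of indices $i$.

The recursion starts with $T(0)=T_0$, and at limit ordinals we take the inductive limit. Suppose $T(i)$ has been defined. We choose a countable set $J_i\subset i$ and a $J_i$-diffuse state $\omega_i$ of $T(i)$ by the following rule.

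- If $I_i\subset i$ and $T(i)$ has an $I_i$-diffuse state whose values on words are given by $f_i$, let $\omega_i$ be such a state, and let $J_i=I_i$.
- Otherwise let $\omega_i$ be any $\emptyset$-diffuse state, and let $J_i=\emptyset$.

Then put $T(i+1)=\mathcal T(T(i),\omega_i)$. We call its $\omega_i$-system $(\ell_{i,k})_k$ the *$i$th system*, and we let $c_{i,1},c_{i,2},c_{i,3}$ be the elements associated with it in §3. Finally, put
$$T=T(\mathfrak c),\qquad A(J)=C^*(T_0,\ c_{j,k}: j\in J,\ 1\le k\le3),\qquad A=A(\mathfrak c).$$
Thus $T$ is nuclear and $A$ is exact. Both have cardinality at most $\mathfrak c$.

Call $J\subset\mathfrak c$ *closed* if $J_i\subset J$ for every $i$ in $J$. Every countable set is contained in a countable closed set. By construction the $j$th system is a system over $T(j)$. The next lemma shows that it remains one when we add later generators which do not depend on it.

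**Lemma 4.1.** *If $J$ is closed and $j\in\mathfrak c\setminus J$, then the $j$th system is a system over $T(J\cup j)$.*

*Proof.* Let $B_\gamma=T((J\cap\gamma)\cup j)$. We prove by induction on $\gamma\le\mathfrak c$ that the $j$th system is a system over $B_\gamma$. For $\gamma\le j+1$ we have $B_\gamma=T(j)$. Limit stages follow by continuity, and $B_{\gamma+1}=B_\gamma$ if $\gamma\notin J$. It remains to pass from $\gamma$ to $\gamma+1$ when $\gamma\in J$ and $\gamma>j$.

Since $J_\gamma\subset J\cap\gamma$, the state $\omega_\gamma$ of $T(\gamma)$ is invariant under a diffuse element of $B_\gamma^{**}$. By the induction hypothesis, Theorem 2.2 applies with $B=B_\gamma$, $C=T(\gamma)$ and $\ell=\ell_{j,k}$. For $b$ in $B_\gamma$ it gives
$$(\ell_{\gamma,m}^*b\ell_{j,k})(\ell_{\gamma,m}^*b\ell_{j,k})^*=\omega_\gamma(b\ell_{j,k}\ell_{j,k}^*b^*)1=0 .$$
Hence
$$\ell_{\gamma,m}^*b\ell_{j,k}=0=\ell_{j,k}^*b\ell_{\gamma,m}\qquad(b\in B_\gamma).\tag{4.1}$$

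Let $x$ be in the $*$-algebra generated by $B_\gamma$ and the $\gamma$th system, which is dense in $B_{\gamma+1}$. Write $x=x_0+x'$ as in Lemma 3.1, applied to the $\gamma$th system with $B_0=B_\gamma$. By (4.1), $\ell_{j,k}^*x'\ell_{j,m}=0$ for all $k,m$. Therefore
$$[\ell_{j,k}^*x\ell_{j,m}]=[\ell_{j,k}^*x_0\ell_{j,m}],$$
and this is a scalar multiple of the identity matrix. ∎

**Proposition 4.2.** *Let $J$ be closed, and let $J\subset\gamma\le\mathfrak c$.*

(a) *For each $j$ in $\gamma\setminus J$, every $J$-diffuse state of $T(\gamma)$ is a vacuum for the $j$th system over $T(J\cup j)$.*

(b) *Two $J$-diffuse states of $T(\gamma)$ which agree on $T(J)$ are equal.*

*Proof.* Part (a) follows from Lemma 4.1 and Theorem 2.2.

For (b), we show by induction on $j\le\gamma$ that the two states agree on $T(J\cup j)$. The only non-trivial step is from $j$ to $j+1$ with $j\notin J$. Let $x$ be in the $*$-algebra generated by $T(J\cup j)$ and the $j$th system. By Lemmas 4.1 and 3.1 we can write $x=x_0+x'$ with $x_0\in T(J\cup j)$. By (a), each of the two states has the same value at $x$ as at $x_0$. ∎

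**Theorem 4.3.** *Let $J$ be a countable closed set, and let $\omega$ be a $J$-diffuse state of $T$. There is an $i<\mathfrak c$ with $J\subset i$ such that:*

(a) *$\omega|_{T(i)}=\omega_i$, and $\omega$ is a vacuum for the $i$th system over $T(i)$;*

(b) *$\omega(c_{i,k}x)=k^{-1}\omega(xc_{i,k})$ for all $x$ in $A$ and $k=1,2,3$.*

*Proof.* Let $f$ record the values of $\omega$ on the words associated with $J$. Choose $i$ such that $J\subset i$ and $(I_i,f_i)=(J,f)$. The state $\omega|_{T(i)}$ shows that the first alternative in the rule applied at stage $i$. Thus $\omega_i$ and $\omega|_{T(i)}$ are $J$-diffuse states which agree on $T(J)$, and by Proposition 4.2(b) they are equal.

For every $j\ge i$ we have $J\cup j=j$. So by Proposition 4.2(a), $\omega$ is a vacuum for the $j$th system over $T(j)$. This proves (a).

Let $c=c_{i,k}$. By Proposition 3.2(a), the identity in (b) holds for $x$ in $A(i+1)$. Suppose it holds on $A(j)$, where $j>i$, and let $x$ be in the $*$-algebra generated by $A(j)$ and $c_{j,1},c_{j,2},c_{j,3}$. Apply Lemma 3.1 to the $j$th system, with $B=T(j)$ and $B_0=A(j)$. We obtain $x_0$ in $A(j)$, and since $c\in T(j)$,
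$$\omega(cx)=\omega(cx_0)=k^{-1}\omega(x_0c)=k^{-1}\omega(xc).$$
Hence the identity holds on $A(j+1)$. Limit stages follow by continuity. ∎

## §5. The Enveloping von Neumann Algebra

Throughout this section, if $\psi$ is a state of $A$, then $s$ is its support projection in $A^{**}$ and $M=sA^{**}s$. Thus $\psi$ is a faithful normal state of $M$. We write $M_\psi$ for its centralizer and $\Delta_\psi$ for its modular operator.

**Lemma 5.1.** *For each $y$ in $M$ there are a countable set $J$ and an element $\tilde y$ of $A(J)^{**}$ such that $\tilde ys=s\tilde y=y$. If $y$ is a unitary of $M$ and $y^n\to0$ $\sigma$-weakly, then $\tilde y$ can be chosen diffuse.*

*Proof.* By Kaplansky's density theorem there is a bounded sequence $(a_n)$ in $A$ such that
$$\psi(|a_n-y|^2)+\psi(|a_n^*-y^*|^2)\to0.$$
All the $a_n$ lie in $A(J)$ for some countable $J$. Let $w$ be a $\sigma$-weak cluster point of $(a_n)$ in $A(J)^{**}$. By lower semicontinuity, $\psi(|w-y|^2)=\psi(|w^*-y^*|^2)=0$. Hence $(w-y)s=(w^*-y^*)s=0$, that is, $ws=sw=y$. This proves the first assertion.

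For the second, let $D$ be the von Neumann algebra generated by $w$ and $1$. The map $x\mapsto xs$ is a normal $*$-homomorphism on $D$. Its kernel is $(1-z)D$ for a central projection $z$ of $D$. It therefore gives an isomorphism of $Dz$ onto $Ds$ which carries $wz$ to $y$. So $wz$ is a unitary of $Dz$ whose powers tend $\sigma$-weakly to $0$, and we take $\tilde y=wz$. ∎

**Theorem 5.2.** *Let $\psi$ be a state of $A$ such that $M_\psi$ is diffuse.*

(a) *$\frac12$ and $\frac13$ are eigenvalues of $\Delta_\psi$.*

(b) *$M$ is a factor.*

(c) *$M$ is of type $\mathrm{III}_1$.*

(d) *$M$ is not injective.*

*Proof.* Since $M_\psi$ is diffuse, it contains a Haar unitary $v$, and then $v^n\to0$ $\sigma$-weakly. Also let $y$ be an arbitrary self-adjoint element of the center of $M$. By Lemma 5.1 there are a countable set $J$, which we may take to be closed, and elements $u,\tilde y$ of $A(J)^{**}$ such that $u$ is diffuse and
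$$us=su=v,\qquad \tilde ys=s\tilde y=y.$$
For $x$ in $A$ we have $\psi(u^*xu)=\psi(v^*(sxs)v)=\psi(x)$. By Lemma 2.3, $\psi$ extends to a $u$-invariant state $\omega$ of $T$, and $\omega$ is $J$-diffuse. Let $i$ be as in Theorem 4.3. By part (a) of that theorem, Proposition 3.2 applies to $\omega$ and the $i$th system over $T(i)$.

(a) Let $c=c_{i,k}$. By Theorem 4.3(b) and normality,
$$\psi(cx)=k^{-1}\psi(xc)\qquad(x\in A^{**}).\tag{5.1}$$
Taking $x=(1-s)c^*$ gives $\psi(c(1-s)c^*)=0$, so that $(1-s)c^*s=0$. Taking $x=c^*(1-s)$ gives $\psi(c^*(1-s)c)=0$, so that $(1-s)cs=0$. Thus $c$ commutes with $s$.

Put $d_k=c_{i,k}s$, an element of $M$. By Proposition 3.2(b), $\psi(d_k^*d_k)=1$. By (5.1), $\psi(d_kx)=k^{-1}\psi(xd_k)$ for all $x$ in $M$. This says that $d_k$ is an eigenvector of $\Delta_\psi$ with eigenvalue $k^{-1}$. In particular $d_1\in M_\psi$.

(b) Let $c=c_{i,1}$ and $d=d_1$. Both $c$ and $\tilde y$ commute with $s$, and $\tilde y\in T(i)^{**}$. Applying Proposition 3.2(b) twice, and using the fact that $y$ is central in $M$, we obtain
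$$\psi(y)^2=\omega(c^*\tilde yc\tilde y)=\psi(d^*ydy)=\psi(d^*dy^2)=\omega(c^*c\tilde y^2)=\psi(y^2).$$
Since $\psi$ is faithful on $M$, $y$ is a scalar.

(c) We use the following results of Connes [7]. For a factor $M$ with a faithful normal state $\psi$, the invariant $S(M)\cap(0,\infty)$ is a closed multiplicative subgroup of $(0,\infty)$. It consists of the positive numbers which lie in the spectrum of $\Delta_{\psi_e}$ for every non-zero projection $e$ in $M_\psi$, where $\psi_e=\psi(e\,\cdot\,e)/\psi(e)$ is regarded as a state of $eMe$. The factor is of type $\mathrm{III}_1$ precisely when this subgroup is all of $(0,\infty)$.

Each $\psi_e$ is also a state of $A$, with support $e$ and with diffuse centralizer $eM_\psi e$. So (a) applies to it. Therefore $S(M)$ contains $\frac12$ and $\frac13$, and these generate a dense subgroup of $(0,\infty)$.

(d) Since $c_{i,1}$ commutes with $s$, Proposition 3.2(c) shows that $d_1$ is circular in $(M,\psi)$. It therefore generates a copy of the free group factor $L(\mathbb F_2)$ ([21]). This copy lies in $M_\psi$, so it is the range of a conditional expectation from $M$. As $L(\mathbb F_2)$ is not injective, neither is $M$. ∎

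**Corollary 5.3.** *$A$ is not of type I, and $A$ has no non-zero representation of type II.*

*Proof.* $A$ contains the CAR algebra, and subalgebras of type I algebras are of type I. If $A$ had a non-zero type II representation, then $A^{**}$ would have a corner $sA^{**}s$ of type $\mathrm{II}_1$ with a faithful normal tracial state. This trace defines a state $\psi$ of $A$ with support $s$, diffuse centralizer, and $\Delta_\psi=1$. That contradicts Theorem 5.2(a). ∎

For the full result we need one more known fact: *every non-zero diffuse $\sigma$-finite von Neumann algebra has a faithful normal state whose centralizer is diffuse* ([9, Theorem 11.1]; see also [10, Lemma 2.1]). As usual, a factor which is not $\sigma$-finite is said to be of type $\mathrm{III}_1$ if its non-zero $\sigma$-finite corners are.

**Theorem 5.4.** *There is a simple, unital, exact $C^*$-algebra $A_1$ of cardinality $\mathfrak c$ such that $A_1^{**}$ is the direct sum of an atomic von Neumann algebra and a single non-injective factor of type $\mathrm{III}_1$. In particular, $A_1$ is not of type I, and statements* (2), (3) *and* (4) *of §1 are false for $A_1$.*

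*Proof.* Let $N$ be the diffuse part of $A^{**}$. Since $A$ is not of type I, Sakai's theorem (1) shows that $N\ne0$.

Suppose $z_1$ and $z_2$ are non-zero orthogonal central projections of $N$. Apply the fact just quoted to a non-zero $\sigma$-finite corner of $z_jN$. This gives a state $\psi_j$ of $A$, with support $s_j\le z_j$, whose centralizer is diffuse. For $\psi=\frac12(\psi_1+\psi_2)$ we have
$$M=s_1A^{**}s_1\oplus s_2A^{**}s_2,$$
and $M_\psi$ is the direct sum of the two centralizers. This contradicts Theorem 5.2(b). Hence $N$ is a factor. By the same fact and Theorem 5.2(c),(d), every non-zero $\sigma$-finite corner of $N$ is non-injective and of type $\mathrm{III}_1$. So the same is true of $N$.

Now let $A_1$ be the quotient of $A$ by a maximal ideal. It is simple, unital, and of cardinality $\mathfrak c$. It is exact, because quotients of exact algebras are exact (a theorem of Kirchberg; see [6]). Since $T_0$ is simple, it embeds in $A_1$. Thus $A_1$ is not of type I, and the diffuse part of $A_1^{**}$ is non-zero. But $A_1^{**}$ is a direct summand of $A^{**}$, so its diffuse part is $N$. ∎

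The size of the example cannot be reduced. The counting argument below is like the one used for Naimark's problem in [1].

**Proposition 5.5.** *If $B$ is a unital $C^*$-algebra and the diffuse part of $B^{**}$ is a non-zero factor, then the density character of $B$ is at least $\mathfrak c$.*

*Proof.* Let $N$ be this factor. Since $B^{**}$ is not atomic, $B$ has a self-adjoint element $a$ with uncountable spectrum ([11]). Choose $\mathfrak c$ mutually singular non-atomic probability measures $\mu_t$ on the spectrum of $a$. Each $\mu_t$ is invariant under a Haar unitary $u_t$ in the summand $L^\infty(\mu_t)$ of $C^*(1,a)^{**}$. By Lemma 2.3 it extends to a $u_t$-invariant state $\psi_t$ of $B$.

By Lemma 2.1, $\psi_t$ vanishes on the compact operators in each type I factor summand of $B^{**}$. Being normal, it vanishes on the whole summand. Thus the $\psi_t$ are normal states of $N$, and their mutual distances are $2$. So the predual of $N$ has density character at least $\mathfrak c$.

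On the other hand, the factor $N$ acts faithfully on the GNS space of any one $\psi_t$. Hence the density character of its predual is at most that of $B$. ∎

## §6. Concluding Remarks

1. The CAR algebra can be replaced as $T_0$ by any separable, simple, unital $C^*$-algebra which contains it unitally. Only the exactness assertion is affected. Every separable $C^*$-algebra embeds in such a $T_0$, and hence in a simple $C^*$-algebra whose bidual has the form described in Theorem 5.4.

2. The algebra $A_1$ is not nuclear, since its bidual is not injective. The nuclear algebra $T$ does not help, because the identity in Theorem 4.3(b) is asserted only for $x$ in $A$. We do not know whether every nuclear $C^*$-algebra which is not of type I has a representation of type II.

3. Proposition 5.5 concerns the full conclusion of Theorem 5.4, and not merely the absence of type II representations. Under the continuum hypothesis $A_1$ has density character $\aleph_1$. We do not know whether ZFC alone provides a non-type I algebra of density character $\aleph_1$ without type II representations.

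4. We have made no attempt to control the atomic part. It would be interesting to know whether the present construction can be combined with that of [20] to produce a simple $C^*$-algebra whose bidual has a two-dimensional center.
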